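\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\oW}{\overline W}
\newcommand{\tW}{\widetilde W}
\newcommand{\eps}{\varepsilon}

\title{The number of distinct favourite sites of a simple random walk.\\ Solution of a problem of Erd\H os and R\'ev\'esz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\alpha(n)$ be the number of sites which, at some time up to $n$, have been a most visited site of the simple random walk on $\Z$. Erd\H os and R\'ev\'esz conjectured that $\alpha(n)$ is bounded by a power of $\log n$, and asked for its limit behaviour. We prove that $\alpha(n)/(\log n)^3$ converges almost surely and in $L^1$ to $\cH/(12\pi)$, where $\cH\in(0,\infty)$ is a constant of Pickands type attached to the leftmost particle of a Poisson system of Brownian motions. We also find the limit law of the number of further visits during which a favourite site keeps its rank.

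\medskip\noindent\emph{Keywords:} favourite site, local time, inverse local time, excursions, Brownian sheet, moving boundary, Pickands constant.

\noindent\emph{MSC:} 60G50, 60J55, 60F15, 60G70.
\end{abstract}

\section{Introduction}

\noindent{\bf 1.1} Let $(S_n)$ be the simple symmetric random walk on $\Z$ started at $0$, and set
\[
\xi(x,n):=\#\{0\le i\le n:\ S_i=x\},\qquad \xi^*(n):=\max_x\xi(x,n).
\]
The elements of $F_n:=\{x:\ \xi(x,n)=\xi^*(n)\}$ are the \emph{favourite sites} at time $n$. Their study goes back to Erd\H os and R\'ev\'esz \cite{ER84}. Bass and Griffin \cite{BG} showed that they escape to infinity, and the rate of escape was investigated further in \cite{LS,Bass}. T\'oth \cite{Toth} proved that $\#F_n\le3$ for all large $n$, and Ding and Shen \cite{DS} proved that the value $3$ occurs infinitely often.

These results concern the favourites at one given time. Erd\H os and R\'ev\'esz also considered their whole history, through
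\[
\alpha(n):=\#\big(F_0\cup F_1\cup\dots\cup F_n\big).
\]
They conjectured that $\alpha(n)<(\log n)^c$ for some $c$ and asked how $\alpha(n)$ behaves; see \cite{ER84,ER87} and the lists of open problems in \cite{Rev,ST}. In the plane, a bound of this kind follows from the bound on $\#F_n$ in \cite{HLOZ}, because there the maximal local time is only of order $(\log n)^2$. On the line it is of order $\sqrt n$, so the same argument gives no more than the size of the range. We know of no earlier polylogarithmic bound in dimension one.

\medskip
\noindent{\bf 1.2} We prove the conjecture and answer the question:
\begin{equation}\label{main}
\lim_{n\to\infty}\frac{\alpha(n)}{(\log n)^3}=\frac{\cH}{12\pi}\qquad\text{a.s. and in }L^1 .
\end{equation}
The constant $\cH$ is defined in \eqref{defH} and lies in $[1/(8\pi),\,e^2/(2\pi)]$. We do not know it in closed form.

Our approach resembles the method by which Chabriac, Lagnoux, Mercier and Vallois \cite[Lemmas 4.1 and 4.2]{CLMV} study the highest complete excursion of a reflected Brownian motion. They trade the fixed time for a sum over the values of the local time, a clock in which the excursions are i.i.d., and they cut the path at its maximum into independent pieces. We apply two similar operations to the local time profile. We sum over the candidate site $x$, take the number $k$ of visits to $x$ as the clock, and cut the profile at $x$. The site is a favourite when both halves stay below $k$. Each new excursion from $x$ perturbs the halves slightly, so the question becomes one about a random moving boundary.

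The exponent $3$ has the following heuristic explanation. Seen from its maximum $k$, the profile has about $\log k$ scales, and at one of them a competitor lies at relative distance about $1/\log k$. A relative increase of $k$ of order $(\log k)^{-2}$ is then enough for it to take the lead. Thus about $(\log k)^2$ new favourites appear whenever $k$ doubles.

Several tools come from elsewhere. The branching description of local times is due to Knight \cite{Knight}, and is the basis of \cite{Toth,DS}. The approximation of local time differences by a Brownian sheet goes back to \cite{Yor,CCFR}. For deterministic moving boundaries, the relevant summability condition is that of Uchiyama \cite{Uch}, and the use of the mean position on the survival event follows \cite{DSW}. The passage from short windows to long ones is the double sum method of Pickands \cite{Pick}.

\medskip
\noindent{\bf 1.3} Section \ref{sec2} contains the results on Brownian objects. In Section \ref{sec3} we turn to the random walk. Proposition \ref{p:first} gives exact first moments and Proposition \ref{p:bounds} gives the bounds needed to add them up. The main results, Theorems \ref{t:hold} and \ref{t:main}, are deduced from them. All proofs are in Section \ref{sec4}.

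\section{Theoretical results}\label{sec2}

\subsection{Notation}

1) The real parameter $m$ is large, $T>0$ is fixed, and
\[
K:=\log m,\qquad \delta=\delta_m:=\frac{\pi}{2K^2},\qquad Y:=\lfloor mK^{-7/2}\rfloor,\qquad e_y:=K^{-1/9}\big(1+Y^{-1/4}y^{3/4}\big).
\]
We write $I_0:=[1,1+T\delta]$. The positive constants $c,C$ may change from line to line and may depend on $T$. The supremum norm is denoted by $\|\cdot\|$.

2) A real functional $\Phi$ of bounded functions on $[0,T]$ is \emph{admissible} if it is nondecreasing and satisfies $\Phi(\gamma+b)=\Phi(\gamma)+b$ for $b\in\R$ and $\Phi(b\gamma)=b\Phi(\gamma)$ for $b\ge0$. It is then $1$-Lipschitz and lies between $\inf\gamma$ and $\sup\gamma$. Examples are the value at a point, the supremum or infimum over an interval, and the minimum of finitely many admissible functionals. With $B$ a standard Brownian motion, we set
\[
\mu(\Phi):=\E\,\Phi(B),\qquad \Phi_m(\gamma):=\Phi\big(t\mapsto\gamma(1+\delta t)\big).
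\]

3) $(W_y(u);\ y\ge0,\ 0\le u\le2)$ is a Brownian sheet, with covariance $(y\wedge y')(u\wedge u')$, and $(\cF_y)$ is its filtration in $y$. We put
\[
\oW_y:=\tfrac12(W_{y-1}+W_y),\qquad N_y:=W_y(1),\qquad R_y(t):=\delta^{-1/2}\big(W_y(1+\delta t)-N_y\big),\quad t\le T,
\]
where $\oW_y$ is used only for integers $y\ge1$. Thus $N$ is a Brownian motion and $R$ is an independent Brownian sheet.

\subsection{A Poisson system of Brownian particles}

Let $\pi_0=0$, and let $\pi_1<\pi_2<\cdots$ be a Poisson process of unit intensity on $(0,\infty)$. Let $X_0,X_1,\dots$ be Brownian motions started from these points, with independent increments. Define
\begin{equation}\label{defH}
H(T):=\E\exp\Big(\max_{0\le t\le T}\ \min_{n\ge0}X_n(t)\Big),\qquad \cH:=\inf_{T>0}\frac{H(T)}T .
\end{equation}
On a bounded time interval only finitely many particles come below the maximum of $X_0$. Hence the minimum is continuous in $t$, and by dominated convergence $H$ is finite and continuous.

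\begin{propo}\label{p:poisson}
If $\Phi_1,\dots,\Phi_r$ are admissible, then
\[
\sum_{\emptyset\ne S\subset\{1,\dots,r\}}(-1)^{\#S+1}\exp\mu\Big(\min_{i\in S}\Phi_i\Big)=\E\exp\Big(\max_i\ \min_n\Phi_i(X_n)\Big).
\]
\end{propo}

\subsection{A Brownian sheet above a moving boundary}

We begin with upper bounds. Given $a\ge0$, an interval $I\subset[0,2]$ and an integer $1\le n\le Y$, let
\[
A_n(I):=\Big\{\max_I\oW_y\ge-a-e_y\ \text{ for }y=1,\dots,n\Big\}.
\]
Let $s_n$ be the number of $i\ge-1$ such that $\min_{I_0}\oW_y\le a+e_y$ for some $y\le n$ in $(2^i,2^{i+1}]$. It counts the scales at which the sheet comes close to the boundary.

\begin{propo}\label{p:apriori}
\begin{enumerate}
\item $\E[16^{s_n};A_n(I_0)]\le Ce^{a}n^{-1/2}$.
\item Let $K^{-10}\le u\le1$, $I_1:=[u(1-3\delta),u]$ and $r:=K^2\log(1/u)$. There is a number $p$, independent of $n$ and $a$, such that $1+c\sqrt{r\wedge K}/K\le p\le3/2$ and
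\[
\P\big(A_n(I_0)\cap A_n(I_1)\big)\le Ce^a\exp\big(C\log^2(2/u)\big)\,n^{-p/2}.
\]
\item Let $\tau$ be a stopping time with $\P(\tau>n)\le\Lambda n^{-p/2}$ for $1\le n\le Y$, where $\Lambda\ge1$ and $1\le p\le3/2$. Then $\E[N_n^2+\|R_n\|^2;\tau>n]\le C\Lambda n^{1-p/2}$ for these $n$.
\end{enumerate}
\end{propo}

The next result gives the exact effect of the boundary. For $a\in\R$ and an admissible $\Phi$, set
\[
\tau_\pm:=\min\{y\ge1:\ a+\Phi_m(\oW_y)<\pm e_y\}.
\]

\begin{propo}\label{p:exact}
There is a function $h$, which depends neither on $T$, nor on $\Phi$, nor on the sign, such that
\[
\lim_{m\to\infty}\E\big[(a+N_Y)\vee0;\ \tau_\pm>Y\big]=h(a)\,e^{\mu(\Phi)/2}.
\]
\end{propo}

\section{Application to the favourite sites}\label{sec3}

\subsection{The local time as a clock}

Let $\sigma_{x,k}$ be the time of the $k$-th visit to $x$, and set
\[
\Gamma_{x,y}(k):=k-\xi(x+y,\sigma_{x,k}),\qquad V_k:=\{x:\ \Gamma_{x,y}(k)\ge0\text{ for all }y\ne0\}.
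\]
So $V_k$ consists of the sites which receive $k$ visits before any site receives $k+1$. The first of them, $v_k$, is the only $x$ for which all these inequalities are strict. A real level $k\ge1$ always stands for $\lfloor k\rfloor$. For an interval $J$ we write $V(J):=\bigcup_{k\in J}V_k$, and we put $\beta(m):=\#V([1,m])$. A site which is a favourite at some time was already one at its latest visit. Therefore
\begin{equation}\label{sandwich}
\beta(\xi^*(n)-1)\le\alpha(n)\le\beta(\xi^*(n)).
\end{equation}

For an admissible $\Phi$, let $E_x(\Phi)$ be the event that
\[
\Phi\big(t\mapsto\Gamma_{x,y}(m(1+\delta t))\big)\ge0\quad\text{for all }y\ne0,
\]
and let $E^\circ_x(\Phi)$ be the same event with strict inequalities.

\begin{propo}\label{p:first}
As $m\to\infty$, both $\sum_x\P(E_x(\Phi))$ and $\sum_x\P(E^\circ_x(\Phi))$ converge to $e^{\mu(\Phi)}$.
\end{propo}

\begin{propo}\label{p:bounds}
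Let $J_m:=[m,m(1+\delta_m)]$. The following bounds hold with absolute constants.
\begin{enumerate}
\item $\P(x\in V(J_m))\le C/m$ for every $x$.
\item $\#V(J_m)=D'+D''$, where $D',D''\ge0$, $\E[D'^2]\le C$ and $\E D''\le CK^{-1/9}$.
\item If the right endpoint of $J_{m'}$ is $um$ with $K^{-10}\le u\le1$, and $r=K^2\log(1/u)$, then
\[
\E\#\big(V(J_{m'})\cap V(J_m)\big)\le Ce^{-c\sqrt{r\wedge K}}.
\]
\end{enumerate}
\end{propo}

\subsection{Limit theorems}

Proposition \ref{p:first} tells us how long a favourite keeps its rank.

\begin{theorem}\label{t:hold}
Let $s>0$ and $m':=m\big(1+s(\log m)^{-2}\big)$. As $m\to\infty$,
\[
\P(v_{m'}=v_m)\to e^{-\sqrt s/\pi},\qquad \P\big(v_m\in V_k\text{ for all }k\in[m,m']\big)\to e^{-2\sqrt s/\pi}.
\]
\end{theorem}

Together, Propositions \ref{p:first} and \ref{p:bounds} solve the problem of Erd\H os and R\'ev\'esz.

\begin{theorem}\label{t:main}
We have $\cH=\lim_{T\to\infty}H(T)/T$ and $1/(8\pi)\le\cH\le e^2/(2\pi)$. Moreover, almost surely and in $L^1$,
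\[
\lim_{m\to\infty}\frac{\beta(m)}{(\log m)^3}=\frac{2\cH}{3\pi},\qquad \lim_{n\to\infty}\frac{\alpha(n)}{(\log n)^3}=\frac{\cH}{12\pi}.
\]
\end{theorem}

\section{Proofs}\label{sec4}

\subsection{Proof of Proposition \ref{p:poisson}}

Let $\Phi$ be admissible, $\phi:=\Phi(B)$ and $M:=\min_n\Phi(X_n)$. The variables $\Phi(X_n)-\pi_n$ are independent copies of $\phi$, so
\[
\P(M>z)=\P(\phi>z)\exp\big(-\E[(z-\phi)\vee0]\big).
\]
The function $z\mapsto\E[z\wedge\phi]$ has derivative $\P(\phi>z)$ almost everywhere. Hence
\[
\E e^M=\int_\R e^z\,\P(M>z)\,dz=\int_\R\P(\phi>z)\,e^{\E[z\wedge\phi]}\,dz=e^{\mu(\Phi)} .
\]
Apply this to each $\min_{i\in S}\Phi_i$, and use the identity $\max_ib_i=\sum_{S\neq\emptyset}(-1)^{\#S+1}\min_{i\in S}b_i$. \qed

\subsection{Proof of Proposition \ref{p:apriori}}

Let $(z_s)$ be a planar Brownian motion started at $0$, and let $n_1,n_2$ be unit vectors making an angle $\theta\in[0,K^{-1/2}]$. Set
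\[
d(z):=(z\cdot n_1)\wedge(z\cdot n_2),\qquad p:=\frac{\pi}{\pi-\theta},\qquad \lambda_i:=2^{-i/2}\min_{2^i\le s\le2^{i+1}}d(z_s).
\]
The set $\{d\ge0\}$ is a cone of opening $\pi/p$.

\begin{lemma}\label{l:cone}
Let $\eta_i\ge0$ be real numbers and $\varpi_i:=\1_{\{\lambda_i>\eta_i\}}+16\cdot\1_{\{|\lambda_i|\le\eta_i\}}$. If $2^l\le m$, then
\[
\E\prod_{0\le i<l}\varpi_i\le C\,2^{-pl/2}\prod_{0\le i<l}(1+C\eta_i)^2 .
\]
\end{lemma}

\begin{proof}
We first check that, uniformly in $p\in[1,2]$ and for $z$ in the cone,
\begin{equation}\label{cone}
\P_z\big(d\ge0\text{ during }[0,s]\big)\le C\,d(z)\,|z|^{p-1}s^{-p/2}.
\end{equation}
By scaling, take $s=1$. If $|z|\ge1$, this follows from the bound $d(z)$ for a half-plane. If $\rho=|z|<1$, use the heat kernel of the cone in polar coordinates (see \cite{BS}),
\[
\frac{2p}\pi e^{-(\rho^2+\rho'^2)/2}\sum_{j\ge1}\mathrm I_{jp}(\rho\rho')\sin(jp\varphi)\sin(jp\varphi').
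\]
Here $|\sin(jp\varphi)|\le2j\,d(z)/\rho$, and the modified Bessel functions satisfy $\mathrm I_{jp}(\rho\rho')\le\rho^p\mathrm I_j(\rho')$ and $\sum_jj\,\mathrm I_j(\rho')\le\rho'e^{\rho'}$. Integration gives \eqref{cone}.

Let $Q_l$ be the expectation in the lemma, restricted to the event that $|z_s|\le K\sqrt s$ on $[1,2^l]$. The complement of this event contributes at most $Cm^4e^{-cK^2}\le 1/m$. We split $Q_l$ according to the last $i<l$ with $|\lambda_i|\le\eta_i$.

If there is none, the path stays in the cone during $[1,2^l]$, which has probability at most $C2^{-pl/2}$ by \eqref{cone}. The case $i=l-1$ contributes at most $C\eta_iQ_i$. Indeed, given the path up to time $2^i$, the variable $\lambda_i$ is the minimum of two variables with bounded densities.

Let $i\le l-2$ and $b:=\eta_i2^{i/2}$. Stop the path at the first time in $[2^i,2^{i+1}]$ at which $d\le b$. It must then remain for a time at least $2^{l-1}$ in $\{d\ge-b\}$, which is a translate of the cone by a vector of length at most $2b$. By \eqref{cone}, and since $K^{p-1}\le C$, this has conditional probability at most
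\[
Cb\,(2K2^{i/2}+2b)^{p-1}2^{-pl/2}\le C\eta_i(1+\eta_i)2^{p(i-l)/2}.
\]
Altogether $2^{pl/2}Q_l\le C+C\sum_{i<l}\eta_i(1+\eta_i)2^{pi/2}Q_i$, and the discrete Gronwall inequality concludes.
\end{proof}

\noindent\emph{Proof of items 1 and 2.} We treat them together. For item 1, take $u=1$ and omit whatever concerns $I_1$. We may assume $n\ge3$. Let $l$ be maximal with $2^l\le n-1$.

Let $\tW$ be the Brownian sheet which agrees with $W$ at the half-integers $y-\frac12$ and is completed between them by new independent bridges. These bridges and the differences $W_{y-1/2}-\oW_y$ are independent of $(\oW_y)$. Let $\mathcal N$ be the event that each of them has norm at most $Cy^{1/4}$ at position $y$. Then $\mathcal N$ is independent of $(\oW_y)$, and $\P(\mathcal N)\ge1/2$ if $C$ is large. So it suffices to prove our bounds on $\mathcal N$.

Write $\tW_s(1)=z_s\cdot n_1$ and $u^{-1/2}\tW_s(u)=z_s\cdot n'$, where $z$ is a planar Brownian motion and the unit vectors $n_1,n'$ make the angle $\theta_0=\arccos\sqrt u\ge\sqrt{1-u}$. Let $n_2$ lie between $n_1$ and $n'$, at the angle $\theta:=\theta_0\wedge K^{-1/2}$ from $n_1$. Then $p=\pi/(\pi-\theta)$ is as stated, and $n_2$ is a combination of $n_1$ and $n'$ with nonnegative coefficients of sum at most $2$. Define
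\[
\chi_i:=K2^{-i/2}\sup_{s\le2^{i+2}}\Big(\max_{v\in I_0}|\tW_s(v)-\tW_s(1)|+u^{-1/2}\max_{v\in I_1}\big|\tW_s(v)-\tfrac vu\tW_s(u)\big|\Big).
\]
The family $(\chi_i)$ is independent of $z$. By scaling, its members have uniformly sub-Gaussian tails. Put
\[
\eta_i:=Cu^{-1/2}\big((1+a)2^{-i/4}+(2^i/Y)^{1/4}\big)+C\chi_i/K .
\]
On $\mathcal N\cap A_n(I_0)\cap A_n(I_1)$, both $z_s\cdot n_1$ and $z_s\cdot n'$ are at least $-\frac12\eta_i2^{i/2}$ for $s\in[2^i,2^{i+1}]$ and $i<l$. This is seen first at the half-integers, and then by interpolation. Hence $\lambda_i\ge-\eta_i$ for all $i<l$. Likewise, if a scale $i$ with $0\le i<l$ is counted in $s_n$, then $\lambda_i\le\eta_i$. At most two other scales are counted. Thus $16^{s_n}\le C\prod_{i<l}\varpi_i$ on this event.

Apply Lemma \ref{l:cone} conditionally on $(\chi_i)$. The deterministic parts of the $\eta_i$ produce a factor at most
\[
\exp\big(C\log^2(2(1+a)/u)\big)\le Ce^a\exp\big(C\log^2(2/u)\big).
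\]
The random parts produce $\E\exp(CK^{-1}\sum_{i<l}\chi_i)$, which is bounded by Jensen's inequality because $l\le2K$.

\medskip\noindent\emph{Proof of item 3.} Write $R_n=R_1+\sum_{2^i<n}(R_{2^{i+1}\wedge n}-R_{2^i})$. The $i$-th term is independent of $\{\tau>2^i\}$. By Minkowski's inequality,
\[
\E\big[\|R_n\|^2;\tau>n\big]^{1/2}\le C+C\sum_{2^i<n}2^{i/2}\Lambda^{1/2}2^{-ip/4}\le C\Lambda^{1/2}n^{1/2-p/4}.
\]
The same argument applies to $N$. \qed

\subsection{Proof of Proposition \ref{p:exact}}

Here the constants may depend on $a$. Write $\tau=\tau_\pm$, $\mu=\mu(\Phi)$, and
\[
G_s:=a+\Phi_m(W_s)=a+N_s+\sqrt\delta\,\Phi(R_s),\qquad f(n):=\E[G_n;\tau>n].
\]
The event $\{\tau>n\}$ is contained in $A_n(I_0)$, taken with the parameter $|a|$. So Proposition \ref{p:apriori} gives, for $n\le Y$,
\begin{equation}\label{mom}
\P(\tau>n)\le Cn^{-1/2},\qquad \E\big[G_n^2+\|R_n\|^2;\tau>n\big]\le Cn^{1/2}.
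\end{equation}
Fix an integer $L\ge4$, and let $\eps_n:=n^{-1/4}+K^{-1/9}(n/Y)^{1/4}$. An index $L$ marks a constant which may depend on $L$.

\medskip\noindent{\bf 1)} \emph{The overshoot.} Let $2\le n\le n'\le Ln\wedge Y$ and $\rho:=e_{Ln}+\max_{n\le y\le Ln}\|W_y-W_{y-1}\|$. By the definition of $\tau$ and the Lipschitz property, $G_n\ge-\rho$ on $\{\tau>n\}$, and $|G_\tau|\le2\rho$ on $\{n<\tau\le n'\}$. As $\rho$ is independent of $\{\tau>n-1\}$, we have $\E[\rho;\tau>n]\le C_L\eps_n$. Optional stopping for $N$ now yields
\begin{equation}\label{os}
f(n')-f(n)=\sqrt\delta\;\E\big[\Phi(R_{\tau\wedge n'})-\Phi(R_n);\tau>n\big]+O_L(\eps_n).
\end{equation}
By \eqref{mom}, the expectation on the right is $O_L(1)$. We also see that the negative part of $G_n$ has expectation $O_L(\eps_n)$ on $\{\tau>n\}$.

\medskip\noindent{\bf 2)} \emph{The drift over one block.} Take $n'=Ln\le Y$ and work on $\{\tau>n\}$. Let $N'_s:=N_{n+s}-N_n$, $R'_s:=R_{n+s}-R_n$ and $\ell:=(L-1)n$. Set
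\[
\kappa(b):=\inf\{s\ge0:\ G_n+N'_s\le b\},\qquad\tau':=(\tau-n)\wedge\ell,\qquad\tau^0:=\kappa(0)\wedge\ell .
\]
The Lipschitz property gives
\begin{equation}\label{lip}
\big|\Phi(R_{\tau\wedge Ln})-\Phi(R_n)-\Phi(R'_{\tau^0})\big|\le2\|R_n\|+\|R'_{\tau'}-R'_{\tau^0}\| .
\end{equation}
The first term on the right has expectation $O(1)$ on $\{\tau>n\}$, by \eqref{mom}.

To bound the second, let $\rho'$ be the sum of $e_{Ln}$, of $\sqrt\delta\max_{s\le\ell}\|R'_s\|$, and of twice the largest oscillation of $W$ over a unit interval in $[n,Ln]$. This variable is independent of $\cF_n$, and $\rho'/\sqrt n\to0$ in probability as $n,m\to\infty$. On $\{\rho'<\eta\sqrt n\}$, both $\tau'$ and $\tau^0$ lie between $\kappa(\eta\sqrt n)\wedge\ell$ and $(\kappa(-\eta\sqrt n)+1)\wedge\ell$. Moreover $\kappa(-\eta\sqrt n)-\kappa(\eta\sqrt n)$ is stochastically at most $4\eta^2n$ times the hitting time of $1$ by a Brownian motion. Hence $|\tau'-\tau^0|/n\to0$ in conditional probability, uniformly in the past. By scaling and continuity of the sheet, $\E[\|R'_{\tau'}-R'_{\tau^0}\|\mid\cF_n]=o(\sqrt n)$ uniformly. So the second term has expectation at most $1$ on $\{\tau>n\}$, once $n$ and $m$ are large enough in terms of $L$.

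Next, $R'$ is independent of $\cF_n$ and $N'$, and $R'_s$ has the law of $\sqrt s\,B$. Therefore
\[
\E[\Phi(R'_{\tau^0})\mid\cF_n]=\mu\,\E[\sqrt{\tau^0}\mid\cF_n]=\mu\sqrt n\;\psi\big((G_n\vee0)/\sqrt n\big),
\]
where
\[
\psi(g):=\frac12\int_0^{L-1}\P\big(|B(1)|\le g/\sqrt s\big)\frac{ds}{\sqrt s}.
\]
We have $\P(|B(1)|\le b)=\sqrt{2/\pi}\,b+O(b^3)$. Splitting the integral at $s=1+g^2$, we find
\[
\Big|\psi(g)-\frac{g\log L}{\sqrt{2\pi}}\Big|\le C(1+g^2),\qquad g\ge0,
\]
with $C$ independent of $L$. We insert this in \eqref{os}, use \eqref{mom} and \eqref{lip}, and note that $\sqrt{\delta/2\pi}=1/(2K)$. This gives
\begin{equation}\label{rec}
f(Ln)=\Big(1+\frac{\mu\log L}{2K}\Big)f(n)+O(1/K)+O_L(\eps_n),
\end{equation}
where the constant in $O(1/K)$ does not depend on $L$.

\medskip\noindent{\bf 3)} \emph{Iteration.} Start from a fixed $n_0$, large in terms of $L$. There are $(1+o(1))K/\log L$ complete blocks between $n_0$ and $Y$. The last, incomplete, block changes $f$ by $o(1)$, by \eqref{os}. The $\eps_n$ along the blocks add up to $O(n_0^{-1/4}+K^{-1/9})$. As $m\to\infty$, dominated convergence shows that $f(n_0)$ tends to
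\[
h_{n_0}(a):=\E\big[a+N_{n_0};\ a+\tfrac12(N_{y-1}+N_y)\ge0\text{ for }1\le y\le n_0\big].
\]
So \eqref{rec} implies
\[
\limsup_{m\to\infty}\big|f(Y)-e^{\mu/2}h_{n_0}(a)\big|\le C/\log L+C_Ln_0^{-1/4}.
\]
Let $n_0\to\infty$ and then $L\to\infty$. It follows that $h_{n_0}(a)$ has a limit $h(a)$, and that $f(Y)\to e^{\mu/2}h(a)$. Finally, by \eqref{mom} and step 1, replacing $G_Y$ by $(a+N_Y)\vee0$ changes $f(Y)$ by $o(1)$. \qed

\subsection{The profile seen from a site}

By symmetry we consider only $x\ge0$. Let $Z^\pm_y(k)$, $y\ge1$, be the number of steps from $x\pm(y-1)$ to $x\pm y$ before time $\sigma_{x,k}$. Let $\omega^\pm_{y,i}$ be the number of steps from $x\pm y$ away from $x$ between the $(i-1)$-th and the $i$-th step from that site towards $x$. These variables are i.i.d., with $\P(\omega=j)=2^{-j-1}$ for $j\ge0$, and they are independent of the directions of the departures from $x$. For all $k$ simultaneously,
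\begin{equation}\label{RK}
Z^\pm_{y+1}(k)=\sum_{i\le Z^\pm_y(k)+\iota^\pm_y}\omega^\pm_{y,i},\qquad \xi(x\pm y,\sigma_{x,k})=Z^\pm_y(k)+Z^\pm_{y+1}(k)+\iota^\pm_y,
\end{equation}
where $\iota^+_y=0$ and $\iota^-_y=\1_{\{y\le x\}}$. Also $Z_1^+(k)+Z_1^-(k)=k-1$, and $Z_1^+(k)-Z_1^-(k)$ is a simple random walk in $k$. This is Knight's description \cite{Knight}.

The sums that we have to estimate involve only the law of $\Gamma_{x,\cdot}$ for each $x$ separately. We may therefore build all these profiles from a single array $\omega$ and a single pair $Z_1^\pm$. The processes $Z^\pm_y$, $y\le Y+1$, are then the same for all $x\ge Y$.

The rows $y\le Y$ can be replaced by Brownian sheets.

\begin{lemma}\label{l:couple}
On an enlarged space there are independent processes $w,W^+,W^-$, where $2w$ is a standard Brownian motion and $W^\pm$ are Brownian sheets, and an event $\cG$ with $\P(\cG^c)\le m^{-20}$, with the following properties. The $\sigma$-field $\cZ$ generated by these objects, by $Z_1^\pm$ and by the rows $y\le Y$ is independent of the rows $y>Y$. On $\cG$, for all $x\ge0$, $0\le y\le Y$ and $1/m\le u\le2$,
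\begin{equation}\label{c1}
\Big|\lfloor mu\rfloor-2Z^\pm_{y+1}(mu)-2\sqrt m\big(\pm w(u)+W^\pm_y(u)\big)\Big|\le\tfrac14\sqrt m\,e_y ,
\end{equation}
and for $u\in I_0$,
\begin{equation}\label{c2}
|w(u)-w(1)|\le e_0/4,\qquad|W^\pm_Y(u)-W^\pm_Y(1)|\le e_Y,\qquad|w(u)|+|W_Y^\pm(u)|\le C\sqrt{KY}.
\end{equation}
\end{lemma}

\begin{proof}
We drop the sign. Let $U_y(n):=\sum_{i\le n}(\omega_{y,i}-1)$, whose steps have variance $2$. For small $|\theta|$ we have $\E e^{\theta(U_y(n)-U_y(n'))}\le e^{C\theta^2|n-n'|}$. Suppose that $n_j,n_j'$ depend only on $Z_1$ and the rows before $j$. The exponential supermartingale then shows that, outside an event of probability $m^{-30}$,
\begin{equation}\label{bern}
\sum_{j\le y}|n_j-n'_j|\le v\quad\text{implies}\quad\Big|\sum_{j\le y}\big(U_j(n_j)-U_j(n_j')\big)\Big|\le C(\sqrt{vK}+K),
\end{equation}
for given $y$ and $v$. Fix $k\le2m$, and recall that $Z_{y+1}(k)=Z_1(k)+\sum_{j\le y}\big(U_j(Z_j(k)+\iota_j)+\iota_j\big)$.

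First take $n_j=Z_j(k)+\iota_j$ and $n'_j=0$. By induction on $y\le Y+1$ we get $|Z_y(k)-k/2|\le C\sqrt{myK}$, and in particular $Z_y(k)\le 2m$. Then take $n'_j=\lfloor k/2\rfloor$ and $v=Cy\sqrt{myK}$. This gives
\[
k-2Z_{y+1}(k)=k-2Z_1(k)-2\sum_{j\le y}U_j(\lfloor k/2\rfloor)+O\big(K^{3/4}m^{1/4}y^{3/4}+y\big).
\]
We take a union bound over $k$, $y$, the sign and $x\le Y$.

The Koml\'os--Major--Tusn\'ady theorem \cite{KMT} couples the first $n$ partial sums of centred i.i.d.\ variables having exponential moments with a Brownian motion, in such a way that the maximal error exceeds $C\log n+z$ with probability at most $Ce^{-cz}$. We apply it to each row separately and to $Z_1^+-Z_1^-$. Outside an event of probability $m^{-25}$, we obtain for all $u$ and $j\le Y$
\begin{align*}
-U_j(\lfloor mu/2\rfloor)&=\sqrt m\,\big(W_j(u)-W_{j-1}(u)\big)+O(K),\\
\lfloor mu\rfloor-2Z^\pm_1(mu)&=\pm2\sqrt m\,w(u)+O(K).
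\end{align*}
The sheets are completed at the remaining values of $y$ with independent randomness. The total error is
\[
O\big(K^{3/4}m^{1/4}y^{3/4}+(y+1)K\big)=O\big(K^{-1/8}\sqrt m\,(1+Y^{-1/4}y^{3/4})\big),
\]
which proves \eqref{c1}. The bounds \eqref{c2} are Gaussian tail estimates, since $\sqrt{\delta K}=O(K^{-1/2})$.
\end{proof}

By \eqref{RK} and \eqref{c1}, on $\cG$ we have
\begin{equation}\label{c3}
\Big|\frac{\Gamma_{x,\pm y}(mu)}{2\sqrt m}-\big(\pm w(u)+\oW^\pm_y(u)\big)\Big|\le\frac{e_y}4,\qquad1\le y\le Y .
\end{equation}

Beyond distance $Y$, the variation of the level can be neglected. Let $k_0:=\lfloor m\rfloor$ and $k_1:=\lfloor m(1+T\delta)\rfloor$, and define
\begin{align*}
O_x&:=\{\xi(x+y,\sigma_{x,k_0})\le k_1\text{ for all }|y|>Y\},\\
O^\circ_x&:=\{\xi(x+y,\sigma_{x,k_1})<k_0\text{ for all }|y|>Y\}\ \subset\ O_x .
\end{align*}
On $O_x^\circ$, all the $\Gamma_{x,y}(k)$ with $|y|>Y$ and $k_0\le k\le k_1$ are positive. If for each $|y|>Y$ one of them is nonnegative, then $O_x$ holds. Put
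\[
g_\pm:=\big(\pm w(1)+W^\pm_Y(1)\big)\vee0,\qquad\eps:=K^{-1/9}\sqrt Y .
\]

\begin{lemma}\label{l:outer}
We always have $\sum_{x\ge0}\P(O_x\mid\cZ)\le Cm$. On $\cG$,
\begin{gather}
\P(O_x\mid\cZ)\le Cm^{-1}(g_++\eps)(g_-+\eps),\qquad x\ge0,\label{o1}\\
\sum_{x\ge Y}\P(O_x\mid\cZ)=\big(g_++O(\eps)\big)\big(g_-+O(\eps)\big),\label{o2}
\end{gather}
and \eqref{o2} also holds for $O^\circ_x$.
\end{lemma}

\begin{proof}
Let $b\in[m/3,2m]$. Consider the branching chain $(Z_j)$ in \eqref{RK}, started from $z$, with $\iota=1$ during the first $i$ steps and $\iota=0$ afterwards. Let $q_i(z)$ be the probability that it never exceeds $b$. Clearly $q_i\le q_0$, and $q_i(z)=0$ for $z>b$. Assume $z\le b$, and let $\kappa$ be the first time the chain exceeds $b$.

If $\iota\equiv0$, the chain dies out within $n=\lceil m\rceil$ steps with probability $(n/(n+1))^z\ge c$. If $\iota\equiv1$, then $Z_n$ dominates a geometric variable of mean $n$, so it exceeds $b$ with probability at least $c$. In both cases the time until passage or extinction has an exponential tail at scale $m$. This gives the first assertion. It also shows that, in the sums below, the terms $x>m^2$ are negligible.

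An increment from a state in $[0,b]$ exceeds $K\sqrt m$ in absolute value with probability at most $e^{-cK^2}$, and has an exponential tail beyond that value. Hence the overshoot $Z_\kappa-b$ is $O(K\sqrt m)$ in $L^2$. Optional stopping for the martingale $Z$, in the case $\iota\equiv0$, gives
\[
q_0(z)=1-z/b+O(K/\sqrt m).
\]
In the case $\iota\equiv1$, the function $\varphi(z):=z^2/(4b)-z$ satisfies
\[
\E[\varphi(Z_{j+1})-\varphi(Z_j)\mid Z_j]=-(1-Z_j/b)+3/(4b).
\]
As $\E\kappa\le Cm$, we obtain
\[
\sum_{i\ge0}q_i(z)=\E\sum_{j<\kappa}q_0(Z_j)=\varphi(z)-\varphi(b)+O(K\sqrt m)=\frac{b-z}2+\frac{(b-z)^2}{4b}+O(K\sqrt m).
\]

Now $O_x^\circ$ holds if $Z^\pm_y(k_1)\le k_0/2-1$ for all $y>Y$. Conversely, $O_x$ implies $Z^\pm_y(k_0)\le k_1/2+K\sqrt m$ for all $y>Y$, outside an event of conditional probability $Ce^{-cK^2}$. Indeed, after the first passage above this level, $O_x$ would require a drop of at least $2K\sqrt m$ at the next step.

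In both cases the barrier is $b=m/2+O(m/K^2)$ and the starting point is $z=Z^\pm_{Y+1}(k)$, with $k=k_0$ or $k_1$. Since $m/K^2=O(\sqrt m\,\eps)$, the bounds \eqref{c1} and \eqref{c2} give
\[
(b-z)\vee0=\sqrt m\,\big(g_\pm+O(\eps)\big),\qquad (b-z)^2/b=O(KY)=O(\sqrt m\,\eps).
\]
The two sides are independent given $\cZ$. The right side contributes $q_0=2m^{-1/2}(g_++O(\eps))$. For $x\ge Y$ the left side contributes $q_{x-Y}$, and these terms add up to $\frac12\sqrt m\,(g_-+O(\eps))$. This proves \eqref{o2}, and \eqref{o1} follows from $q_i\le q_0$.
\end{proof}

We record a consequence. Let $\Xi_x\in[0,m^5]$ be $\cZ$-measurable, and suppose that $\Xi_x\le\Xi$ on $\cG$ for all $x\ge 0$, where $\Xi\ge0$. Then
\begin{equation}\label{transfer}
\sum_{x\ge0}\E[\Xi_x;O_x]\le C\,\E\big[\Xi\,(g_++\sqrt Y)(g_-+\sqrt Y)\big]+m^{-10}.
\end{equation}
Below, $A_Y^\pm(I)$ and $s_Y^\pm$ denote the objects of Proposition \ref{p:apriori} built from $W^\pm$ with $a=\|w\|$. Given $w$, the two sides are independent. By items 1 and 3 of that proposition and the Cauchy--Schwarz inequality,
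\begin{equation}\label{side}
\E\big[4^{s^\pm_Y}(g_\pm+\sqrt Y);\,A^\pm_Y(I_0)\,\big|\,w\big]\le Ce^{C\|w\|}.
\end{equation}
The right-hand side has moments of all orders.

\subsection{Proof of Proposition \ref{p:first}}

Let $\mathcal A_x$ be the event that the inequalities defining $E_x(\Phi)$ hold for $0<|y|\le Y$, and let $\mathcal A^\circ_x$ be its strict version. Then
\[
\mathcal A^\circ_x\cap O^\circ_x\subset E^\circ_x(\Phi)\subset E_x(\Phi)\subset\mathcal A_x\cap O_x .
\]
Apply the definition of $\tau_+$ to the sheet $W^+$ with $a=w(1)$, and to the sheet $W^-$ with $a=-w(1)$. Let $\mathcal S_+$ be the event that both times exceed $Y$. Define $\mathcal S_-$ in the same way from $\tau_-$. By \eqref{c2} and \eqref{c3}, on $\cG$ we have
\[
\mathcal S_+\subset\mathcal A^\circ_x\subset\mathcal A_x\subset\mathcal S_-\subset A_Y^+(I_0)\cap A_Y^-(I_0).
\]
By \eqref{o1} and \eqref{side}, the sites $|x|<Y$ contribute $O(Y/m)=o(1)$. For the others we use \eqref{o2}. Its error terms contribute $O(K^{-1/9})$, again by \eqref{side}, and $\cG^c$ is negligible. So, up to $o(1)$, both sums lie between $2\E[g_+g_-;\mathcal S_+]$ and $2\E[g_+g_-;\mathcal S_-]$.

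Condition on $w$ and apply Proposition \ref{p:exact} on each side, with domination provided by \eqref{side}. Both bounds converge to
\[
2\,\E\big[h(w(1))\,h(-w(1))\big]\,e^{\mu(\Phi)}.
\]
For $\Phi(\gamma)=\gamma(0)$ we have $\mu(\Phi)=0$ and $\sum_x\P(E_x^\circ(\Phi))=\sum_x\P(v_m=x)=1$. Hence the constant factor equals $1$. \qed

\subsection{Proof of Proposition \ref{p:bounds}}

We take $T=2$. If $x\in V(J_m)$, then $O_x$ holds and, for each $y\ne0$, $\Gamma_{x,y}$ is nonnegative somewhere in $J_m$. On $\cG$, by \eqref{c3}, this last condition for $|y|\le Y$ implies $A^+_Y(I_0)\cap A^-_Y(I_0)$.

\medskip\noindent{\bf 1)} Item 1 now follows from \eqref{o1} and \eqref{side}.

\medskip\noindent{\bf 2)} For a finite set $V\subset\Z$ and $x\in V$, let $s(x,V)$ be the number of intervals $(2^i,2^{i+1}]$, $i\ge-1$, which contain a distance from $x$ to another point of $V$. We claim that
\[
\sum_{x\in V}4^{-s(x,V)}\le1 .
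\]
This is clear for a single point. If $V$ has diameter $d>0$, cut it into four pieces of diameter at most $d/4$. Every $x$ is at distance at least $d/2$ from some point of $V$, and such a distance lies in a scale that $x$ does not see within its own piece. The claim follows by induction on $\#V$. By the Cauchy--Schwarz inequality it gives
\begin{equation}\label{kraft}
(\#V)^2\le\sum_{x\in V}4^{s(x,V)} .
\end{equation}

Suppose now that $x$ and $x+y$ both belong to $V(J_m)$, say $x+y\in V_{k'}$ with $k_0\le k'<k_1$. At time $\sigma_{x+y,k'}$ the site $x$ has been visited $k''\le k'$ times. The level $k:=(k''+1)\vee k_0$ satisfies $k_0\le k\le k'+1\le k_1$ and $\sigma_{x,k}>\sigma_{x+y,k'}$. Therefore
\begin{equation}\label{tie}
\xi(x+y,\sigma_{x,k})\ge k'\ge k_0,\qquad\Gamma_{x,y}(k)\le1 .
\end{equation}

Let $D':=\#V(J_m)$ if $V(J_m)$ has diameter at most $2Y$, and $D':=0$ otherwise. Let $D'':=\#V(J_m)-D'$.

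In the first case, by \eqref{tie}, $s(x,V(J_m))$ exceeds by at most $2$ the number of scales which contain some $|y|\le Y$ with $\min_{k_0\le k\le k_1}\Gamma_{x,y}(k)\le1$. This number is $\cZ$-measurable. On $\cG$ it is at most $s_Y^++s_Y^-$, by \eqref{c3}. So \eqref{kraft}, \eqref{transfer} and \eqref{side} give $\E[D'^2]\le C$.

In the second case, every $x\in V(J_m)$ is at distance more than $Y$ from another point of this set. By \eqref{tie}, the event $O_x\setminus O_x^\circ$ occurs. Lemma \ref{l:outer} shows that on $\cG$
\[
\sum_{x\ge Y}\P(O_x\setminus O_x^\circ\mid\cZ)\le C\eps\,(g_++g_-+\eps).
\]
The sites $|x|<Y$ contribute $O(Y/m)$, by item 1. With \eqref{side}, this gives $\E D''\le CK^{-1/9}$.

\medskip\noindent{\bf 3)} We have $J_{m'}\subset mI_1$. If $x$ also belongs to $V(J_{m'})$, the constraints for $|y|\le Y$ imply, on $\cG$, that $A^\pm_Y(I_1)$ hold as well. By items 2 and 3 of Proposition \ref{p:apriori},
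\[
\E\big[g_\pm+\sqrt Y;\,A_Y^\pm(I_0)\cap A_Y^\pm(I_1)\,\big|\,w\big]\le Ce^{C\|w\|}\exp\big(C\log^2(2/u)\big)\,Y^{(1-p)/2}.
\]
So \eqref{transfer} yields the bound $C\exp\big(C\log^2(2/u)-c\sqrt{r\wedge K}\big)$. If $r\le K^2$, then $\log(2/u)\le2$. Otherwise $r\wedge K=K$ and $\log^2(2/u)\le C(\log K)^2=o(\sqrt K)$. Item 3 follows in both cases. \qed

\subsection{Proof of Theorem \ref{t:hold}}

Let $t:=2s/\pi$, so that $m'=m(1+\delta t)$. For $\Phi(\gamma)=\gamma(0)\wedge\gamma(t)$ we have
\[
\P(v_{m'}=v_m)=\sum_x\P(E^\circ_x(\Phi)),\qquad\mu(\Phi)=-\sqrt{t/2\pi}=-\sqrt s/\pi .
\]
For $\Phi(\gamma)=\inf_{[0,t]}\gamma$, the second probability lies between the two sums of Proposition \ref{p:first}, and $\mu(\Phi)=-\sqrt{2t/\pi}=-2\sqrt s/\pi$. \qed

\subsection{Proof of Theorem \ref{t:main}}

\noindent{\bf 1)} \emph{One window.} We show that
\begin{equation}\label{window}
\lim_{m\to\infty}\E\#V\big([m,m(1+T\delta)]\big)=H(T).
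\end{equation}
Divide $[0,T]$ into $r$ equal closed intervals, with left endpoints $t_1,\dots,t_r$. Let $\Phi_i$ be the value at $t_i$, and let $\Phi_i'$ be the supremum over the $i$-th interval. Then
\[
\bigcup_iE_x(\Phi_i)\ \subset\ \big\{x\in V([m,m(1+T\delta)])\big\}\ \subset\ \bigcup_iE_x(\Phi'_i).
\]
Note that $\bigcap_{i\in S}E_x(\Phi_i)=E_x(\min_{i\in S}\Phi_i)$, and similarly for the $\Phi'_i$. We use inclusion--exclusion and Propositions \ref{p:first} and \ref{p:poisson}. The lower and upper limits in \eqref{window} then lie between
\[
\E\exp\big(\max_i\min_n\Phi_i(X_n)\big)\quad\text{and}\quad\E\exp\big(\max_i\min_n\Phi'_i(X_n)\big).
\]
Only finitely many particles matter, and their paths are continuous. So both expressions tend to $H(T)$ as $r\to\infty$, by dominated convergence.

Since $m\delta_m$ is increasing, a window with parameter $T+T'$ is covered by two consecutive windows with parameters $T$ and $T'$. Thus $H$ is subadditive, and $H(T)/T\to\cH$. Taking $r=1$ above gives $H(T)\le e^{\sqrt{2T/\pi}}$, and the choice $T=2\pi$ gives $\cH\le e^2/(2\pi)$.

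For the lower bound, let $u_i:=v_{m(1+\delta t_i)}$. There are at least $r^2/\#\{(i,j):u_i=u_j\}$ distinct sites among $u_1,\dots,u_r$. By Proposition \ref{p:first}, $\P(u_i=u_j)\to e^{-\sqrt{|t_i-t_j|/2\pi}}$. Apply Jensen's inequality, and let $m$ and then $r$ tend to infinity. This gives
\[
H(T)\ge T^2\Big/\int_0^T\!\!\int_0^Te^{-\sqrt{|t-t'|/2\pi}}\,dt\,dt'\ge\frac T{8\pi}.
\]

\medskip\noindent{\bf 2)} \emph{Early favourites do not return.} Let $k\ge1$ be an integer and $x\in V([1,k])$, say $x>0$. When the walk first hits $x$, no site has been visited more than $k$ times. The numbers of visits to $jk$ before the first visit to $(j+1)k$, $j\ge0$, are independent geometric variables of mean $2k$. Each exceeds $k$ with probability at least $1/2$. Hence
\[
\P\big(x\in V([1,k])\big)\le2^{-\lfloor|x|/k\rfloor}.
\]
We use this for $|x|>mK^{-6}$, and item 1 of Proposition \ref{p:bounds} for the other sites. We get
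\begin{equation}\label{far}
\E\#\big(V(J_m)\cap V([1,mK^{-8}])\big)\le CK^{-6}.
\end{equation}

\medskip\noindent{\bf 3)} \emph{The mean.} Starting from a large $m_0$, define $m_{i+1}:=m_i(1+\delta_{m_i})$. Then $\log m_{i+1}-\log m_i\sim\pi/(2\log^2m_i)$, so that
\[
i\sim\frac2{3\pi}(\log m_i)^3 .
\]
Let $T$ be an integer. We have $m_{i+T}=m_i(1+(T+o(1))\delta_{m_i})$. By \eqref{window} and the continuity of $H$, it follows that $\E\#V([m_i,m_{i+T}])\to H(T)$.

The increment $\beta(m_{i+T})-\beta(m_i)$ equals $\#V([m_i,m_{i+T}])$ minus the number of points of this set which already lie in $V([1,m_i])$. We bound the mean of the latter number by comparing $J_{m_{i+l}}$, $0\le l<T$, with the earlier windows $J_{m_{i-l'}}$, $l'\ge1$. Here $K=\log m_{i+l}$. The levels below $m_{i+l}K^{-8}$ are handled by \eqref{far}. There remain $O(K^2\log K)$ windows, to which item 3 of Proposition \ref{p:bounds} applies with $r\ge c(l+l'-1)$. The mean is therefore at most
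\[
\sum_{l\ge0}\sum_{l'\ge1}Ce^{-c\sqrt{l+l'-1}}+o(1)\le C_0+o(1),
\]
where $C_0$ does not depend on $T$. Thus the lower and upper limits of $\E\beta(m_i)/i$ lie between $(H(T)-C_0)/T$ and $H(T)/T$. Letting $T\to\infty$, we obtain
\begin{equation}\label{mean}
\E\beta(m)\sim\frac{2\cH}{3\pi}(\log m)^3 .
\end{equation}

\medskip\noindent{\bf 4)} \emph{Truncation.} From now on $m=2^j$, so that $K=j\log2$. Let
\[
D_j:=\beta(2m)-\beta(m),\qquad D^*_j:=\#\big(V([m,2m])\setminus V([mK^{-9},m])\big),\qquad\widehat D_j:=D^*_j\wedge j^{5/2}.
\]
The interval $[m,2m]$ is covered by $O(j^2)$ windows $J_{m'}$. By \eqref{far}, $0\le\E[D_j^*-D_j]\le Cj^{-4}$. By item 2 of Proposition \ref{p:bounds}, $D_j^*$ is at most the sum of a variable with second moment $O(j^4)$ and a variable with mean $O(j^{2-1/9})$. Therefore
\begin{equation}\label{trunc}
\E|D_j-\widehat D_j|\le Cj^{2-1/9},\qquad\E\widehat D_j\le Cj^2 .
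\end{equation}
In particular $\sum_jj^{-3}|D_j-\widehat D_j|<\infty$ almost surely. By Kronecker's lemma, $\sum_{j\le l}|D_j-\widehat D_j|=o(l^3)$ almost surely.

\medskip\noindent{\bf 5)} \emph{Decoupling.} Let $n_j:=\lfloor m^2K^{-40}\rfloor$ and $n'_j:=\lceil m^2K^4\rceil$, and consider the restarted walk $(S_{n_j+i}-S_{n_j})_{i\ge0}$. If its maximal local time exceeds $2m$ within $n'_j$ steps, these steps determine its version of $\widehat D_j$, which we call $\widetilde D_j$. Otherwise we set $\widetilde D_j:=0$. The second case has probability at most $Ce^{-cK^2}$, since it forces the range to have at least $n_j'/(2m)$ points.

With probability at least $1-Ce^{-cK^2}$, the sites visited up to time $n_j$ lie in $[-mK^{-19},mK^{-19}]$. By item 1 of Proposition \ref{p:bounds}, this interval meets $V([mK^{-9},2m+1])$ with probability at most $CK^2\log K\cdot K^{-10}\le CK^{-7}$. Suppose that the first event occurs and the second does not.

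Discarding the first $n_j$ steps can only lower the local times, and leaves them unchanged outside that interval. Let $k\in[mK^{-9},2m]$. As $v_{k+1}$ lies outside the interval, the maximal local time reaches $k+1$ at the same moment for both walks. The sites which have $k$ visits just before that moment are also the same. So the two walks have the same sets $V_k$, up to translation by $S_{n_j}$. We conclude that
\begin{equation}\label{dec}
\P(\widetilde D_j\ne\widehat D_j)\le Cj^{-7}.
\end{equation}

For $j,j'\le l$ with $|j-j'|\ge C\log l$, the variables $\widetilde D_j$ and $\widetilde D_{j'}$ depend on disjoint sets of steps, and so they are independent. Also $\E\widetilde D_j^2\le j^{5/2}\E\widetilde D_j\le Cj^{9/2}$. Hence
\[
\operatorname{Var}\Big(\sum_{j\le l}\widetilde D_j\Big)\le Cl^{11/2}\log l .
\]
Chebyshev's inequality and the Borel--Cantelli lemma show that $\sum_{j\le l}(\widetilde D_j-\E\widetilde D_j)=o(l^3)$ almost surely, along $l=\lfloor\gamma^i\rfloor$, for every fixed $\gamma>1$. By \eqref{trunc}, \eqref{dec} and step 4, the same holds for $\beta(2^{l+1})-\E\beta(2^{l+1})$. Now use \eqref{mean} and the monotonicity of $\beta$, and let $\gamma\downarrow1$. This gives
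\[
\frac{\beta(m)}{(\log m)^3}\to\frac{2\cH}{3\pi}\quad\text{a.s.}
\]
The convergence also holds in $L^1$, by \eqref{mean} and Scheff\'e's lemma.

\medskip\noindent{\bf 6)} \emph{Back to ordinary time.} Kesten \cite{Kes} proved that $\limsup\xi^*(n)/\sqrt{2n\log\log n}=1$ almost surely. On the other hand $\xi^*(n)\ge n/(2\max_{i\le n}|S_i|+1)$. With the law of the iterated logarithm for $S$, these facts give $\log\xi^*(n)\sim\frac12\log n$ almost surely. By \eqref{sandwich},
\[
\frac{\alpha(n)}{(\log n)^3}\to\frac18\cdot\frac{2\cH}{3\pi}=\frac{\cH}{12\pi}\quad\text{a.s.}
\]
Finally $\alpha(n)\le\beta(n+1)$, so these ratios are uniformly integrable and converge in $L^1$. \qed

\end{document}
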